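\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Syz}{Syz}

\begin{document}
\title[The Kernel $4$-Unipotent Conjecture]{The kernel $4$-unipotent conjecture for all primes, including $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
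\subjclass[2020]{Primary 12F10, 20F14; Secondary 12G05, 19D45}

\begin{abstract}
The Kernel $n$-Unipotent Conjecture of Min\'a\v{c} and T\^an predicts that the $n$-th term of the Zassenhaus filtration of a maximal pro-$p$ Galois group is cut out by the unipotent representations of dimension $n$ over $\F_p$. We prove it in full for $n=4$. For $p=2$ this needs no hypothesis on the field, and in characteristic not $2$ the fixed field of the fourth term is generated by the radicals $\sqrt{1\pm\sqrt{x}\pm\sqrt{x-1}}$. The proof determines all linear syzygies among the Steinberg relations modulo $p$. We also decide which maximal pro-$p$ Galois groups of elementary type satisfy the conjecture for all $n$. Not all of them do.
\end{abstract}
\maketitle

\section{Introduction}
The theorem of Artin and Schreier on finite absolute Galois groups gave the first indication that few profinite groups are absolute Galois groups. More than fifty years later, the Merkurjev--Suslin theorem \cite{MeSu} made it possible to find restrictions which are already visible in small canonical quotients of these groups. This paper is about the quotients defined by the Zassenhaus filtration.

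Fix a prime $p$. For a field $F$, let $G_F(p)$ be the Galois group of its maximal $p$-extension. For a pro-$p$-group $G$, let $(G_{(n)})$ be the $p$-Zassenhaus filtration. Let $\U_n(\F_p)$ be the group of upper unitriangular $n\times n$ matrices over $\F_p$. All representations are continuous.

\begin{defn}
A pro-$p$-group $G$ has the {\it kernel $n$-unipotent property} if $G_{(n)}$ is the intersection of the kernels of all representations $G\to\U_n(\F_p)$.
\end{defn}

This property was introduced by Efrat \cite{Ef}. Min\'a\v{c} and T\^an \cite{MT1,MT2} proposed the following.

\begin{conj}[Kernel $n$-Unipotent Conjecture]
\label{conj}
If $F$ contains a primitive $p$-th root of unity and $n\geq3$, then $G_F(p)$ has the kernel $n$-unipotent property.
\end{conj}

The case $n=3$ is due to Villegas and Min\'a\v{c}--Spira for $p=2$ (see \cite{MSp}) and to Efrat--Min\'a\v{c} \cite{EM} for $p$ odd. For larger $n$ the results in the literature concern special groups. The property holds for all $n$ for free pro-$p$-groups \cite{Ef}, and for the groups of odd rigid fields and Demushkin groups of rank $2$ \cite{MT2}. Min\'a\v{c} and T\^an also proved it for all Demushkin groups when $n=4$. See \cite{MTTr} for an account of these results, and for a description of $G_{(n)}$ by a wider class of representations. The second conjecture studied in \cite{MT2}, on the vanishing of Massey products, was recently disproved for odd $p$ in \cite{MTTh}. We do not consider it here.

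Our main result is Theorem~\ref{thm:main}: {\it Conjecture~\ref{conj} is true for $n=4$, for every prime $p$ and every field containing a primitive $p$-th root of unity.} Moreover, one representation for each $x\in F\setminus\{0,1\}$ is enough (two if $p=3$). For $p=2$ and ${\rm char}(F)\neq2$ it follows that the fixed field of $G_F(2)_{(4)}$ is
\[
F\Bigl(\sqrt{1\pm\sqrt{x}\pm\sqrt{x-1}}\ :\ x\in F\setminus\{0,1\}\Bigr).
\]

The theorem is deduced from a statement about Milnor $K$-theory, Theorem~\ref{thm:syzygy}. The symbol $\{x,1-x,x-1\}$ is zero for two different reasons, and we show that, modulo $p$, this accounts for all linear syzygies among the Steinberg relations. With rational coefficients, the corresponding quotient of the space of syzygies is studied through Goncharov's trilogarithmic complex \cite{Go}; see Rudenko \cite{Ru} and Bolbachan \cite{Bo}. Those results disregard torsion and cannot be reduced modulo $p$. Our Section~\ref{sec:rational} nevertheless owes its plan to \cite{Ru}, which in turn builds on the filtration by degree of Milnor \cite{Mi} and Bass--Tate \cite{BT}. The difficulty is to carry out this plan without dividing by any integer, in particular by $2$.

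Our second result, Theorem~\ref{thm:classification}, concerns all $n$ at once. A group $G_F(p)$ of elementary type has the kernel $n$-unipotent property for every $n$ if and only if it has the form
\[
\Z_p^r\rtimes(H_1*\cdots*H_m),
\]
where the action is by a character and each $H_i$ is $\Z_p$, $\Z/2\Z$, or a Demushkin group of rank at least $3$. By a recent preprint of Pstr\k{a}gowski \cite{Ps}, this covers every field with finitely many $p$-th power classes. In particular, Conjecture~\ref{conj} is false for $n\geq p^4+3$. We do not determine here the least $n$ for which it fails.

The paper is organized as follows. Section~\ref{sec:review} fixes notation and states the results which we quote. In Section~\ref{sec:deform} we deform any relation among Steinberg elements to zero along the affine line. In Section~\ref{sec:rational} we show that such a deformation is constant up to the obvious syzygies. Section~\ref{sec:main} contains the proof of the main theorem, and Section~\ref{sec:comparison} derives its analogue for the descending $2$-central series. Section~\ref{sec:elementary} treats groups of elementary type.

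\section{Review of filtrations and symbols}
\label{sec:review}
Let $G$ be a pro-$p$-group with descending central series $(G_i)$. Let $I$ be the augmentation ideal of $\F_p[[G]]$. By theorems of Jennings and Lazard (see \cite[Chapters 11 and 12]{DDMS}),
\[
G_{(m)}=\{g\in G\mid g-1\in I^m\}=\prod_{ip^j\geq m}G_i^{p^j}.
\]
All subgroups and ideals are understood to be closed. Put $\gr_m(G)=I^m/I^{m+1}$ and $\gr(G)=\bigoplus_m\gr_m(G)$. The {\it superdiagonal} of a representation $\rho\colon G\to\U_{m+1}(\F_p)$ is the sequence of characters $(\rho_{12},\ldots,\rho_{m,m+1})$. We have
\begin{equation}
\label{eq:corner}
\rho\bigl((g_1-1)\cdots(g_m-1)\bigr)=\rho_{12}(g_1)\cdots\rho_{m,m+1}(g_m)\,e_{1,m+1}.
\end{equation}
Also $\rho(I^{m+1})=0$, so $\rho$ is trivial on $G_{(m+1)}$.

For a commutative ring $B$, let $V(B)=B^\times/B^{\times p}$. We use the same letter for a unit and its class, and write $\epsilon$ for the class of $-1$. Inside a tensor, $-a$ always means the class of the unit $-a$. Let $\Lambda(B)$ be the tensor algebra of $V(B)$ over $\F_p$ modulo the elements $a\otimes(-a)$, with product written $\wedge$. Then $a\wedge b=-(b\wedge a)$ and $a\wedge a=a\wedge\epsilon$.

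For $p$ odd, $\Lambda(B)$ is the exterior algebra. For $p=2$ it is the symmetric algebra modulo the elements $a^2+\epsilon a$, which depend additively on $a$. So if an ordered basis of $V(B)$ contains $\epsilon$ whenever $\epsilon\neq0$, then the ordered monomials in which only $\epsilon$ may be repeated form a basis of $\Lambda(B)$.

Let $B^\flat$ be the set of $x\in B$ such that $x$ and $1-x$ are units. Put $\{x\}=x\wedge(1-x)$, and let $L(B)\subseteq\Lambda^2(B)$ be the span of the $\{x\}$ with $x\in B^\flat$. Over a field, expansion gives the usual identities
\begin{gather}
\{x\}+\{1-x\}=0,\qquad \{x\}+\{x^{-1}\}=0,\label{eq:two}\\
\{x\}-\{y\}+\Bigl\{\frac yx\Bigr\}-\Bigl\{\frac{y(1-x)}{x(1-y)}\Bigr\}+\Bigl\{\frac{1-x}{1-y}\Bigr\}=0\qquad(x\neq y).\label{eq:five}
\end{gather}
If $v$ is one of the last three arguments in \eqref{eq:five}, then $1-v$ is, respectively,
\begin{equation}
\label{eq:complement}
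\frac{x-y}{x},\qquad \frac{x-y}{x(1-y)},\qquad \frac{x-y}{1-y}.
\end{equation}

If $B$ is a field, or a semi-local ring containing an infinite field, then $\Lambda(B)$ modulo the ideal generated by $L(B)$ is the Milnor ring $K^M_*(B)/p$; see \cite[Section 2]{Ke}. We shall use the next theorem for $n\leq3$. For fields it is due to Merkurjev--Suslin, Rost and Voevodsky \cite{MeSu,Vo}. Its extension to rings is \cite[Theorem 7.8]{Ke}.

\begin{thm}
\label{thm:Kerz}
Let $B$ be a field, or a semi-local ring containing an infinite field, in which $p$ is invertible. Then the Galois symbol $K_n^M(B)/p\to H^n_{\text{\rm\'et}}(B,\mu_p^{\otimes n})$ is an isomorphism for $n\geq1$.
\end{thm}

The Bloch group $\mathcal B(F)$ of an infinite field is defined as follows. Take the free abelian group on $F^\flat$ modulo the five-term relations of the shape \eqref{eq:five}. Then $\mathcal B(F)$ is the kernel of the map $[x]\mapsto x\otimes(1-x)$ from this group to $(F^\times\otimes F^\times)/\langle a\otimes b+b\otimes a\rangle$.

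\begin{thm}[Suslin]
\label{thm:Suslin}
\leavevmode
\begin{enumerate}
\item[(a)] If a field $E$ contains a primitive $p$-th root of unity $\zeta$, then every element of $K_2(E)$ killed by $p$ is a symbol $\{\zeta,z\}$ \cite[Theorem 1.8]{Su1}.
\item[(b)] If $F$ is infinite, then $\mathcal B(F)\to\mathcal B(F(t))$ is an isomorphism \cite[Corollary 5.6]{Su2}.
\end{enumerate}
\end{thm}

Finally, we use the vanishing of triple Massey products, due to Matzri, Efrat--Matzri and Min\'a\v{c}--T\^an \cite{EMa,MT1,MT3}.

\begin{thm}
\label{thm:triple}
Let $F$ contain a primitive $p$-th root of unity. If $\alpha,\beta,\gamma\in H^1(F,\F_p)$ satisfy $\alpha\cup\beta=\beta\cup\gamma=0$, then $(\alpha,\beta,\gamma)$ is the superdiagonal of a representation $G_F(p)\to\U_4(\F_p)$.
\end{thm}

\section{Deformation of relations among Steinberg elements}
\label{sec:deform}
In this section and the next, $F$ is an infinite field containing a primitive $p$-th root of unity $\zeta$, and $E=F(t)$. Let $R\subseteq E$ be the semi-local ring of functions which are regular at $0$ and $1$. Evaluation at these points identifies $R$ modulo its Jacobson radical with $\bar R=F\times F$.

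For a ring $B$, let $C_2(B)$ and $C_3(B)$ be the $\F_p$-vector spaces with bases $B^\flat$ and $B^\flat\times B^\times$. Define $\delta\colon C_n(B)\to\Lambda^n(B)$ by $\delta[x]=\{x\}$ and $\delta[x,a]=\{x\}\wedge a$. The use of a singular semi-local ring in the next proof is modelled on the semi-local simplices of Suslin--Voevodsky \cite{SV} and Geisser--Levine \cite{GL}.

\begin{prop}
\label{prop:deform}
Let $n\in\{2,3\}$. Let $\xi\in C_n(F)$ satisfy $\delta\xi=0$, and assume that its coefficients add up to $0$. Then there is $\eta\in C_n(R)$ with $\delta\eta=0$, $\eta(0)=\xi$ and $\eta(1)=0$.
\end{prop}
\begin{proof}
{\bf Step 1.} We find $\bar\eta\in C_n(\bar R)$ with $\delta\bar\eta=0$ whose two projections to $C_n(F)$ are $\xi$ and $0$. Write $\xi=\sum n_i[g_i]$ and fix a basis element $g$ of $C_n(F)$. Then $\sum n_i[(g_i,g)]$ has the required projections. Its image under $\delta$ lies in the kernel of $\Lambda^n(\bar R)\to\Lambda^n(F)^2$.

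This kernel is the degree $n$ part of the ideal generated by the products $(a,1)\wedge(1,b)$. Indeed, modulo this ideal, $\Lambda^n(\bar R)$ is spanned by monomials coming from a single factor, and the relations $a\wedge(-a)=0$ hold in each factor. So it suffices to write each $(a,1)\wedge(1,b)$, with $a,b\neq1$, as $\delta\gamma$ for some $\gamma\in C_2(\bar R)$ with both projections zero. Take
\[
\gamma=[(x,y)]-[(x',y)]-[(x,y')]+[(x',y')],\qquad x,x',y,y'\in F^\flat.
\]
Then
\[
\delta\gamma=\Bigl(\frac{x}{x'},1\Bigr)\wedge\Bigl(1,\frac{1-y}{1-y'}\Bigr)+\Bigl(1,\frac{y}{y'}\Bigr)\wedge\Bigl(\frac{1-x}{1-x'},1\Bigr).
\]
Choose $y,y'$ with $(1-y)/(1-y')=b$. Choose $c\in F^{\times p}\setminus\{1,a\}$, and put $x'=(c-1)/(c-a)$ and $x=ax'$. Then $(1-x)/(1-x')=c$, so $\delta\gamma=(a,1)\wedge(1,b)$.

{\bf Step 2.} Let $D=R\times_{\bar R}R$, with projections $\pr_1,\pr_2\colon D\to R$. This is a semi-local $F$-algebra. Its spectrum is the union of two closed copies of ${\rm Spec}\,R$ which meet in ${\rm Spec}\,\bar R$. Hence there is a Mayer--Vietoris sequence in \'etale cohomology with coefficients $\F_p\simeq\mu_p$,
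\[
H^{n-1}(R)^2\to H^{n-1}(\bar R)\to H^n(D)\to H^n(R)^2.
\]
The first map is onto, because $H^{n-1}(F)$ is generated by symbols and $R^\times\to\bar R^\times$ is onto. So the last map is injective. By Theorem~\ref{thm:Kerz}, $K_n^M(D)/p\to(K_n^M(R)/p)^2$ is injective.

{\bf Step 3.} Lift $\bar\eta$ to $\eta_1\in C_n(R)$. The kernel of $\Lambda(R)\to\Lambda(\bar R)$ is generated by the units which map to $1$. So $\delta\eta_1=\sum u_j\wedge\omega_j$ for such units $u_j$. Let $\Delta\colon R\to D$ be the diagonal, and put
\[
\omega=\sum(u_j,1)\wedge\Delta(\omega_j)\in\Lambda^n(D).
\]
Then $\pr_1\omega=\delta\eta_1$ and $\pr_2\omega=0$. By Step 2, $\omega=\delta\eta_2$ for some $\eta_2\in C_n(D)$. The element $\eta=\eta_1-\pr_1\eta_2+\pr_2\eta_2$ lifts $\bar\eta$ and satisfies $\delta\eta=0$.
\end{proof}

Let $\fp(F)$ be the quotient of $C_2(F)$ by the relations of the shapes \eqref{eq:two} and \eqref{eq:five}.

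\begin{cor}
\label{cor:weight2}
The map $\delta\colon\fp(F)\to L(F)$ is an isomorphism.
\end{cor}
\begin{proof}
For $c\in F$ there is a specialization map $\fp(E)\to\fp(F)$. It sends $[x]$ to $[x(c)]$ if $x(c)\neq0,1,\infty$, and to $0$ otherwise. It clearly respects \eqref{eq:two}. To check \eqref{eq:five}, note that by \eqref{eq:two} the class of a cross-ratio changes sign when two of the four points are exchanged, and that \eqref{eq:five} is the alternating sum over the four-point subsets of five points of $\mathbb P^1(E)$. If some term has non-degenerate specialization, choose a coordinate in which its four points remain distinct at $t=c$. If the fifth point remains distinct from them, we obtain a five-term relation over $F$. Otherwise three terms degenerate and the other two cancel.

Let $\xi\in C_2(F)$ with $\delta\xi=0$. The coefficients in \eqref{eq:five} add up to $1$, so we may assume that those of $\xi$ add up to $0$. Take $\eta$ as in Proposition~\ref{prop:deform} and lift it to $\tilde\eta\in\Z[E^\flat]$.

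In $M=(E^\times\otimes E^\times)/\langle a\otimes(-a)\rangle$ we have $\delta\tilde\eta=p\gamma$ for some $\gamma$. The image of $\gamma$ in $K_2(E)$ is killed by $p$. By Theorem~\ref{thm:Suslin}(a), $\gamma=\zeta\otimes z+\delta\eta'$ with $z\in E^\times$ and $\eta'\in\Z[E^\flat]$. Hence $\delta(\tilde\eta-p\eta')=0$ in $M$. Now $[a]+[a^{-1}]$ maps to $a\otimes(-a)$ in $E^\times\otimes E^\times$. So after subtracting a combination of such sums, $\tilde\eta-p\eta'$ defines an element of $\mathcal B(E)$.

By Theorem~\ref{thm:Suslin}(b), the class of $\eta$ in $\fp(E)$ therefore comes from $\fp(F)$. Its specializations at $0$ and $1$ agree, that is, $\xi=0$ in $\fp(F)$.
\end{proof}

\section{Syzygies over a rational function field}
\label{sec:rational}
For a field $k$, put
\[
\Syz(k)=\ker\bigl(L(k)\otimes V(k)\xrightarrow{\ \wedge\ }\Lambda^3(k)\bigr).
\]
Let $P(k)\subseteq\Syz(k)$ be the span of the elements $\{x\}\otimes(x-1)$, $x\in k^\flat$. By \eqref{eq:two} it is also the span of the elements $\{x\}\otimes(-x)$.

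For $c\in F$, let $s_c\colon E^\times\to F^\times$ send a function to its first non-zero Laurent coefficient at $t=c$. It induces a retraction $\Lambda(E)\to\Lambda(F)$. If $x(c)\neq0,1,\infty$, then $s_c\{x\}=\{x(c)\}$. Otherwise $s_c(1-x)=1$, or $s_c(x)=1$, or $s_c(1-x)=-s_c(x)$, and so $s_c\{x\}=0$. Hence
\begin{equation}
\label{eq:specialize}
s_cL(E)=L(E)\cap\Lambda^2(F)=L(F),\qquad s_cP(E)=P(F).
\end{equation}

The {\it height} of an element of $E^\times$ is the larger of the degrees of its numerator and denominator in lowest terms. Well-order the monic irreducible polynomials of $F[t]$ so that the degree is non-decreasing. Fix one of them, $\pi$, of degree $d$, and put $K=F[t]/(\pi)$. A bar denotes reduction modulo $\pi$. We use the following notation.
\begin{itemize}
\item $U\subseteq E^\times$ is the group generated by $F^\times$ and the $\pi'<\pi$. It contains all non-zero polynomials of degree less than $d$.
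\item $N$ is the kernel of the surjection $U\to K^\times$.
\item $T\subseteq W$ are the images of $N\subseteq U$ in $V(E)$, and $W^+=W\oplus\F_p\pi$. Thus $W=U/U^p$ and $T=\ker(W\to V(K))$.
\item $L_\pi=L(E)\cap(W\wedge W)$ and $L_\pi^+=L(E)\cap(W^+\wedge W^+)$.
\end{itemize}
Each $\omega\in L_\pi^+$ is uniquely of the form $\omega_0+r(\omega)\wedge\pi$ with $\omega_0\in W\wedge W$ and $r(\omega)\in W$. The tame symbol of $\omega$ at $\pi$ is trivial, so $r(\omega)\in T$. The kernel of $r$ is $L_\pi$.

Call $u\in N$ {\it good} if $1-u\in\pi U$. In this case $\{u\}\in L_\pi^+$ and $r(\{u\})=u$. Let $Z\subseteq L_\pi^+$ be the span of the $\{u\}$ with $u$ good. Every $u\in N\setminus\{1\}$ of height less than $2d$ is good, since the numerator of $1-u$ is $\pi$ times a polynomial of degree less than $d$.

\begin{lem}
\label{lem:small}
\leavevmode
\begin{enumerate}
\item[(a)] Every $z\in K^\times$ has a lift $\hat z=A/B\in U$ with $\deg A\leq d/2$ and $\deg B<d/2$.
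\item[(b)] The group $N$ is generated by elements of height less than $3d/2$. In particular $L_\pi^+=L_\pi+Z$.
\item[(c)] The space $L_\pi$ is spanned by the $\{x\}$ such that $x,1-x\in U$ and $x$ has height less than $3d/2$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The condition $\bar A=z\bar B$ is a system of $d$ linear equations in $d+1$ coefficients. In a non-zero solution, both $A$ and $B$ are non-zero.

(b) Let $N'\subseteq N$ be generated by the elements of height less than $3d/2$. It contains all $\hat z\hat w/\widehat{zw}$. It also contains $f/\hat z$ whenever $f\in U$ is a polynomial of degree at most $d$ with residue $z$. Hence $z\mapsto\hat z$ induces a surjective homomorphism $K^\times\to U/N'$ which is a section of reduction. Thus $N'=N$.

(c) Let $\omega\in L_\pi$. If $\omega\in\Lambda^2(F)$, use \eqref{eq:specialize}. Otherwise let $\pi'<\pi$ be the largest irreducible polynomial occurring in $\omega$. By (b) for $\pi'$, we can subtract elements of the stated form from $\omega$ so as to land in $L_{\pi'}$. This process terminates by the well-ordering.
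\end{proof}

\begin{lem}
\label{lem:reduction}
The kernel of the reduction map $L_\pi\to\Lambda^2(K)$ is contained in $Z$.
\end{lem}
\begin{proof}
For $z\in K^\flat$, both $\hat z$ and $1-\hat z$ lie in $U$. Let $\ell(z)$ be the class of $\{\hat z\}$ in $L_\pi^+/Z$. We claim that
\begin{equation}
\label{eq:ell}
\{x\}\equiv\ell(\bar x)\pmod Z\quad\text{if $x,1-x\in U$ and $x$ has height less than $3d/2$.}
\end{equation}
Let $y$ be the chosen lift of $\bar x$; we may assume $y\neq x$. The numerator of $x-y$ is divisible by $\pi$ and has degree less than $2d$. So $x-y\in\pi U$. By \eqref{eq:complement}, the last three arguments in \eqref{eq:five} are good, and the claim follows.

By \eqref{eq:ell}, $\ell$ satisfies \eqref{eq:two}. Let $x,y$ be the chosen lifts of two distinct elements of $K^\flat$. The numerator of $x-y$ has degree less than $d$, so $x-y\in U$. Each argument $v$ in \eqref{eq:five} then satisfies $v,1-v\in U$ and has height at most $d$. By \eqref{eq:ell}, $\ell$ satisfies \eqref{eq:five} as well. Thus $\ell$ is a linear map on $\fp(K)$, which equals $L(K)$ by Corollary~\ref{cor:weight2} applied to $K$. Lemma~\ref{lem:small}(c) and \eqref{eq:ell} now give $\omega\equiv\ell(\bar\omega)\pmod Z$ for all $\omega\in L_\pi$.
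\end{proof}

\begin{lem}
\label{lem:quadratic}
The kernel of $\wedge\colon T\otimes W\to\Lambda^2(E)$ is spanned by the tensors $u\otimes(-u)$ with $u$ good.
\end{lem}
\begin{proof}
Choose an ordered basis $(e_i)$ of $W$ which begins with a basis of $T$ and contains $\epsilon$ if $\epsilon\neq0$. Modulo the tensors $u\otimes(-u)$ with $u\in N$, the space $T\otimes W$ is spanned by the $e_i\otimes e_j$ with $e_i\in T$ and $i<j$, together with $\epsilon\otimes\epsilon$ if $0\neq\epsilon\in T$. These have independent images in $\Lambda^2(E)$. So the kernel is spanned by the $u\otimes(-u)$ with $u\in N$.

Now work in $T\otimes W$ modulo the span of the $u\otimes(-u)$ with $u$ good. For $u,v\in N$, let $q(u)$ and $\beta(u,v)$ be the classes of $u\otimes(-u)$ and $u\otimes v+v\otimes u$. Then $\beta$ is symmetric and bimultiplicative, and
\[
q(uv)=q(u)+q(v)+\beta(u,v),\qquad q(u^{-1})=q(u).
\]
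We must show that $q=0$. Good elements generate $N$, so it is enough to show that $\beta=0$. We know that
\begin{equation}
\label{eq:orth}
\beta(u,v)=0\quad\text{if $u$, $v$ and one of $uv$, $u/v$ have height less than $2d$.}
\end{equation}

For $x\in K^\times$, let $\tilde x$ be its polynomial lift of degree less than $d$. Put $c(x,y)=\tilde x\tilde y/\widetilde{xy}$. For a polynomial $h\in U$ of degree at most $d$ with residue $z$, put $u_h=h/\tilde z$. The $c(x,y)$ and the $u_h$ generate $N$, by the argument of Lemma~\ref{lem:small}(b).

{\bf Step 1: $\beta(u_h,N)=0$.} By \eqref{eq:orth}, $\beta(u_h,u_{h'})=0$. Let $z=\bar h$. The elements
\[
\frac{c(x,z)}{c(x,y)}=\frac{\tilde z\,\widetilde{xy}}{\tilde y\,\widetilde{xz}}
\qquad\text{and}\qquad
u_h\,\frac{c(x,z)}{c(x,y)}=\frac{h\,\widetilde{xy}}{\tilde y\,\widetilde{xz}}
\]
have height less than $2d$. So $\beta(u_h,c(x,y))$ does not depend on $y$. It is zero because $c(x,1)=1$.

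{\bf Step 2: the elements $c(x,y)$.} Let $N_x$ be the group generated by all $c(x,y)$, $y\in K^\times$. The quotients $c(x,z)/c(x,y)$ have height less than $2d$, so $\beta(N_x,N_x)=0$. The element
\[
\frac{c(xy,z)}{c(x,z)c(y,z)}=\frac{c(x,yz)}{c(x,y)c(x,z)}
\]
lies in $N_x$, and by symmetry in $N_y$. Hence it is orthogonal to $N_xN_y$. Expanding the equality $\beta(c(xy,z),c(xy,w))=0$ therefore gives
\begin{equation}
\label{eq:swap}
\beta\bigl(c(x,z),c(y,w)\bigr)=-\beta\bigl(c(y,z),c(x,w)\bigr).
\end{equation}

Let $\Sigma\subseteq K^\times$ be the set of residues of non-zero polynomials of degree at most $d/2$. If $x,w\in\Sigma$, then $c(x,w)=u_h$ with $h=\tilde x\tilde w$. So the right side of \eqref{eq:swap} vanishes by Step 1, and $\beta(N_x,N_w)=0$.

For all $x,y\in K^\times$ we have just seen that $N_{xy}\subseteq N_xN_y$. Also $N_{x^{-1}}\subseteq N_x$, since $c(x^{-1},z)c(x,x^{-1}z)=c(x,x^{-1})$. By Lemma~\ref{lem:small}(a), $\Sigma$ generates $K^\times$. So every $c(y,z)$ lies in the group generated by the $N_x$ with $x\in\Sigma$. Together with Step 1, this proves $\beta=0$.
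\end{proof}

\begin{prop}
\label{prop:constant}
We have $\Syz(E)=\Syz(F)+P(E)$.
\end{prop}
\begin{proof}
Let $\xi\in\Syz(E)\cap(L_\pi^+\otimes W^+)$. By the well-ordering and \eqref{eq:specialize}, it suffices to move $\xi$ into $L_\pi\otimes W$ by adding elements of $P(E)$.

For good $u$ we have $\{u\}\otimes(u-1)\in P(E)$ and $u-1\in\pi U$. Hence
\begin{equation}
\label{eq:Zpi}
Z\otimes\pi\subseteq L_\pi^+\otimes W+P(E).
\end{equation}
Since $L_\pi^+=L_\pi+Z$, we may assume that
\[
\xi=\omega\otimes\pi+\sum\omega_i\otimes w_i,\qquad \omega\in L_\pi,\quad\omega_i\in L_\pi^+,\quad w_i\in W.
\]
The coefficient of $\pi$ in the image of $\xi$ in $\Lambda^3(E)$ is zero. This means that
\begin{equation}
\label{eq:coefficient}
\omega=\sum r(\omega_i)\wedge w_i.
\end{equation}
In particular $\bar\omega=0$, and $\omega\in Z$ by Lemma~\ref{lem:reduction}. Using \eqref{eq:Zpi} again, we may assume that $\omega=0$.

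Now \eqref{eq:coefficient}, for the new $\xi$, and Lemma~\ref{lem:quadratic} give $\sum r(\omega_i)\otimes w_i=\sum n_j\,u_j\otimes(-u_j)$ with $u_j$ good. Then $\xi-\sum n_j\{u_j\}\otimes(-u_j)$ lies in $\ker(r\otimes1)=L_\pi\otimes W$.
\end{proof}

\begin{thm}
\label{thm:syzygy}
Let $p$ be any prime, and let $F$ be an infinite field containing a primitive $p$-th root of unity. Then the kernel of $L(F)\otimes V(F)\to\Lambda^3(F)$ is spanned by the elements $\{x\}\otimes(x-1)$, $x\in F^\flat$.
\end{thm}
\begin{proof}
Represent $\xi\in\Syz(F)$ by an element of $C_3(F)$. By adding a multiple of some $[x,1]$, we make its coefficients add up to $0$. Proposition~\ref{prop:deform} then yields $\eta\in\Syz(E)$ with $s_0\eta=\xi$ and $s_1\eta=0$. By Proposition~\ref{prop:constant}, $\eta=\xi_0+\alpha$ with $\xi_0\in\Syz(F)$ and $\alpha\in P(E)$. Thus $\xi=s_0\alpha-s_1\alpha$, which lies in $P(F)$ by \eqref{eq:specialize}.
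\end{proof}

\section{Kernel $4$-Unipotent Conjecture over arbitrary fields}
\label{sec:main}
Let $F$ be any field containing a primitive $p$-th root of unity, and let $G=G_F(p)$. We identify $V=V(F)$ with $H^1(G,\F_p)$ by the Kummer map $a\mapsto\chi_a$. Let $\sR_2$ be the kernel of the cup product $V\otimes V\to H^2(F,\F_p)$. By Theorem~\ref{thm:Kerz}, it is spanned by the tensors $x\otimes(1-x)$. Put $\sR_3=(\sR_2\otimes V)\cap(V\otimes\sR_2)$.

Choose a free pro-$p$-group $S$ and a surjection $S\to G$ which is an isomorphism on $H^1$. Then $\gr_m(S)$ is the dual of $V^{\otimes m}$. For $s\in S_{(m)}$, let $\phi_s$ be the linear form on $V^{\otimes m}$ given by $s-1$. By \eqref{eq:corner}, for every representation $\rho\colon S\to\U_{m+1}(\F_p)$,
\begin{equation}
\label{eq:phi}
\rho(s)_{1,m+1}=\phi_s(\rho_{12}\otimes\cdots\otimes\rho_{m,m+1}).
\end{equation}

\begin{lem}
\label{lem:dual}
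Let $m\in\{2,3\}$, and let $s\in S_{(m)}$ have image $\sigma\in G$. If $\phi_s$ vanishes on $\sR_m$, then $\sigma\in G_{(m+1)}$.
\end{lem}
\begin{proof}
Let $m=3$, and let $\lambda$ be a continuous linear form on $\F_p[[G]]/I^4$. The function
\[
\kappa(f,g,h)=\lambda\bigl((f-1)(g-1)(h-1)\bigr)
\]
is an element of $V^{\otimes3}$, and $\lambda(\sigma-1)=\phi_s(\kappa)$. Since $(f-1)(g-1)=(fg-1)-(f-1)-(g-1)$, the function $\kappa$ is a coboundary in $(f,g)$ for each fixed $h$. So $\kappa\in\sR_2\otimes V$. In the same way $\kappa\in V\otimes\sR_2$. Hence $\lambda(\sigma-1)=0$ for all $\lambda$, and $\sigma-1\in I^4$. For $m=2$, omit the variable $h$ and replace $I^4$ by $I^3$.
\end{proof}

Define
\[
\partial\colon V^{\otimes3}\to\Lambda^2(F)\otimes V,\qquad \partial(a\otimes b\otimes c)=(a\wedge b)\otimes c-(b\wedge c)\otimes a.
\]

\begin{lem}
\label{lem:Lie}
If $s\in S_3=[[S,S],S]$, then $\phi_s$ vanishes on $\ker\partial$.
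\end{lem}
\begin{proof}
By additivity and continuity, we may assume that $s=[[f,g],h]$. Then
\[
\phi_s(a\otimes b\otimes c)=\psi(a,b)\,c(h)-\psi(b,c)\,a(h),\qquad \psi(a,b)=a(f)b(g)-a(g)b(f).
\]
For $p$ odd, this shows that $\phi_s$ factors through $\partial$.

For $p=2$, it shows that $\phi_s$ factors through the map $\partial'\colon V^{\otimes3}\to{\rm Sym}^2V\otimes V$ given by the same formula as $\partial$. We check that $\ker\partial=\ker\partial'$. If $\partial\kappa=0$, then $\partial'\kappa\in Q\otimes V$, where $Q=\{a^2+\epsilon a\mid a\in V\}$. Moreover $\partial'\kappa$ maps to $0$ in ${\rm Sym}^3V$. Take an ordered basis $(e_i)$ of $V$, with $\epsilon$ as its smallest element if $\epsilon\neq0$. The products $(e_i^2+\epsilon e_i)e_j$ with $e_i\neq\epsilon$ have pairwise distinct leading monomials $e_i^2e_j$. So $Q\otimes V\to{\rm Sym}^3V$ is injective, and $\partial'\kappa=0$.
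\end{proof}

By Theorem~\ref{thm:triple}, for each $x\in F^\flat$ there is a representation $\rho_x\colon G\to\U_4(\F_p)$ with superdiagonal $(\chi_x,\chi_{1-x},\chi_{x-1})$. If $p=3$, there is also one, $\rho'_x$, with superdiagonal $(\chi_x,\chi_x,\chi_x)$. We fix any such choices.

\begin{thm}
\label{thm:main}
Let $p$ be any prime, and let $F$ be a field containing a primitive $p$-th root of unity. Then $G=G_F(p)$ has the kernel $4$-unipotent property. More precisely, $G_{(4)}$ is the intersection of the kernels of the $\rho_x$, $x\in F^\flat$, and, if $p=3$, of the $\rho'_x$.
\end{thm}
\begin{proof}
The group $G_{(4)}$ lies in each kernel. Conversely, let $\sigma$ lie in all of them. Every $\chi_x$ vanishes on $\sigma$, so $\sigma\in G_{(2)}$. Apply \eqref{eq:phi} to a lift of $\sigma$ in $S_{(2)}$ and to the upper left $3\times3$ blocks of the $\rho_x$. The associated form vanishes on all $x\otimes(1-x)$. So $\sigma\in G_{(3)}$ by Lemma~\ref{lem:dual}.

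Lift $\sigma$ to $s\in S_{(3)}$. We claim that $s\in S_3S_{(4)}$. For $p\neq3$ we have $S_{(3)}=S_3S_{(4)}$. For $p=3$, cubing induces a surjective homomorphism $S\to S_{(3)}/S_3S_{(4)}$, so $s\in f^3S_3S_{(4)}$ for some $f\in S$. Since $\partial(x\otimes x\otimes x)=0$, Lemma~\ref{lem:Lie} and \eqref{eq:phi} give
\[
\chi_x(f)^3=\phi_s(x\otimes x\otimes x)=\rho'_x(\sigma)_{14}=0\qquad(x\in F^\flat).
\]
Hence $f\in S_{(2)}$ and $f^3\in S_{(4)}$. This proves the claim.

If $F$ is finite, then $S=\Z_p$ and $S_3=1$, and we are done. Let $F$ be infinite, and put $\tau_x=x\otimes(1-x)\otimes(x-1)$. Then $\partial\tau_x=\{x\}\otimes(x-1)$. Also $\partial\sR_3\subseteq\Syz(F)$, because $\sR_2$ maps into $L(F)$ and $a\wedge b\wedge c=b\wedge c\wedge a$. By Theorem~\ref{thm:syzygy},
\[
\sR_3\subseteq\ker\partial+\sum_{x\in F^\flat}\F_p\tau_x.
\]
The form $\phi_s$ vanishes on $\ker\partial$ by Lemma~\ref{lem:Lie}, and $\phi_s(\tau_x)=\rho_x(\sigma)_{14}=0$. By Lemma~\ref{lem:dual}, $\sigma\in G_{(4)}$.
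\end{proof}

For $p=2$ the representations $\rho_x$ can be written down. We use the familiar description of $\U_4(\F_2)$-extensions by norms from biquadratic extensions; compare \cite{GLMS,MT1}.

\begin{cor}
\label{cor:explicit}
For every field $F$, the group $G_F(2)$ has the kernel $4$-unipotent property. If ${\rm char}(F)\neq2$, the fixed field of $G_F(2)_{(4)}$ is generated over $F$ by the elements
\[
\sqrt{1\pm\sqrt{x}\pm\sqrt{x-1}},\qquad x\in F\setminus\{0,1\},
\]
with all choices of signs.
\end{cor}
\begin{proof}
In characteristic $2$ the group $G_F(2)$ is free, and \cite[Theorem A]{Ef} applies. Assume ${\rm char}(F)\neq2$. Let $A=(\Z/2\Z)^2$, and for $(i,j)\in A$ put $w_{ij}=1+(-1)^i\sqrt x+(-1)^j\sqrt{x-1}$. Then
\[
\prod w_{ij}=(2+2\sqrt x)(2-2\sqrt x)=4(1-x).
\]
The field $M_x$ generated by the four $\sqrt{w_{ij}}$ contains $\sqrt x$ and $\sqrt{x-1}$. The Galois group translates the indices by $(\chi_x,\chi_{x-1})$ and changes the signs of the square roots. This gives a homomorphism $G_F(2)\to\F_2[A]\rtimes A$ whose kernel has fixed field $M_x$. The augmentation of its $\F_2[A]$-component is $\chi_{4(1-x)}=\chi_{1-x}$.

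Now $\U_4(\F_2)\simeq\F_2[A]\rtimes A$. Here $A$ is generated by $1+e_{12}$ and $1+e_{34}$, the upper right $2\times2$ block is the free $\F_2[A]$-module on $e_{23}$, and the augmentation is the $(2,3)$ entry. So our homomorphism can be taken as $\rho_x$ in Theorem~\ref{thm:main}.
\end{proof}

\section{Comparison with the descending $2$-central series}
\label{sec:comparison}
Let $G^{(1)}=G$ and $G^{(i+1)}=(G^{(i)})^2[G^{(i)},G]$. An analogue of Conjecture~\ref{conj} for descending $p$-central series is suggested in \cite[Section 2]{MT2}. Theorem~\ref{thm:main} gives one for $G^{(4)}$, provided that we allow a diagonal on which the cyclotomic character can act. Let $\mathbb B$ be the group of invertible upper triangular $3\times3$ matrices over $\Z/4\Z$.

\begin{cor}
Let ${\rm char}(F)\neq2$ and $G=G_F(2)$. Then $G^{(4)}$ is the intersection of the kernels of all homomorphisms from $G$ to $\U_4(\F_2)$ and to $\mathbb B$.
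\end{cor}
\begin{proof}
We have $\mathbb B=1+J$, where $J$ is the ideal of upper triangular matrices with even diagonal. Since $2\in J$, we get $\mathbb B^{(i)}\subseteq1+J^i$. Also $J^4=0$ and $G^{(4)}\subseteq G_{(4)}$. So $G^{(4)}$ lies in all the kernels.

Let $\sigma$ lie in all the kernels. Then $\sigma\in G_{(4)}$ by Theorem~\ref{thm:main}. Since $G_{(i)}=G^{(i)}$ for $i\leq3$, we have $G_{(4)}=(G^{(2)})^2G^{(4)}$. The group $G^{(2)}/G^{(4)}$ is abelian, so we may assume that $\sigma=\tau^2$ with $\tau\in G^{(2)}$.

For $x\in F^\flat$, the Steinberg relation in $H^2(F,\mu_4^{\otimes2})$ gives a homomorphism $\rho\colon G\to\mathbb B$ whose reduction modulo $2$ has superdiagonal $(\chi_x,\chi_{1-x})$. Its diagonal is $(\theta^2,\theta,1)$, where $\theta$ is the cyclotomic character modulo $4$. As $\rho(\tau)\in1+J^2$, we have $1=\rho(\tau)^2=1+2\rho(\tau)_{13}e_{13}$. So $\rho(\tau)_{13}$ is even for every $x$. By \eqref{eq:phi} and Lemma~\ref{lem:dual}, $\tau\in G_{(3)}=G^{(3)}$. Hence $\sigma\in G^{(4)}$.
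\end{proof}

\section{Kernel Unipotent Conjecture for groups of elementary type}
\label{sec:elementary}
Consider pairs $(G,\theta)$, where $G$ is a pro-$p$-group and $\theta\colon G\to1+p\Z_p$ is a character. The {\it basic} pairs are the trivial pair, $\Z_p$ with any character, $\Z/2\Z$ with the sign character if $p=2$, and the groups $G_k(p)$ of finite extensions $k/\Q_p(\mu_p)$ with the cyclotomic character. The last are Demushkin groups of rank at least $3$. A pair is of {\it elementary type} if it is obtained from basic pairs by free pro-$p$ products and by the operation $G\mapsto\Z_p\rtimes_\theta G$, where $\theta$ is extended trivially on $\Z_p$. According to \cite[Theorem 1.3]{Ps}, if $F$ contains a primitive $p$-th root of unity and $G_F(p)$ is finitely generated, then $G_F(p)$ with its cyclotomic character is of elementary type. Our proofs do not use this result.

The first lemma extends the argument of \cite[Section 5]{MT2}. For $H=1$ and $H=\Z_p$ it gives back the theorem on odd rigid fields.

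\begin{lem}
\label{lem:extension}
Let $G=(\prod_{\mathcal I}\Z_p)\rtimes H$, where the pro-$p$-group $H$ acts by a character, and let $n\geq2$. Then $G$ has the kernel $n$-unipotent property if and only if $H$ has it.
\end{lem}
\begin{proof}
The property clearly passes to the retract $H$. Assume that $H$ has it. Let $zh$, with $z\in\prod_{\mathcal I}\Z_p$ and $h\in H$, be killed by all representations in $\U_n(\F_p)$. Then $h\in H_{(n)}$, so $z$ is killed by all of them.

Let $p^s<n\leq p^{s+1}$. The group $\langle\tau\rangle\rtimes H$, with $\langle\tau\rangle=\Z_p$, acts on $\F_p[[\langle\tau\rangle]]/(\tau-1)^n$. Here $\tau$ acts by multiplication and $H$ by ring automorphisms. This is a representation in $\U_n(\F_p)$ in which $\tau$ has order $p^{s+1}$. Composing it with each coordinate projection, we see that $z$ is a $p^{s+1}$-th power. So $z\in G_{(n)}$.
\end{proof}

From now on all groups are finitely generated. Recall that $\gr(G)$ is the restricted enveloping algebra of $\bigoplus G_{(i)}/G_{(i+1)}$ \cite{Qu}. Also $\gr(H*H')$ is the free product of the algebras $\gr(H)$ and $\gr(H')$. Indeed, modulo any power of the augmentation ideal, $\F_p[[H*H']]$ agrees with the free product of the two group algebras.

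Call $G$ {\it separated} if, for each $m\geq1$, each non-zero element of $\gr_m(G)$ has non-zero image under some representation $G\to\U_{m+1}(\F_p)$. A separated group has the kernel $n$-unipotent property for all $n$.

\begin{lem}
\label{lem:separated}
The groups $\Z_p$, $\Z/2\Z$ (for $p=2$) and the Demushkin groups of rank $d\geq3$ are separated. So is the free product of two separated groups.
\end{lem}
\begin{proof}
For the cyclic groups, use Jordan blocks.

Let $G$ be Demushkin and $V=H^1(G,\F_p)$. The cup product is a non-degenerate tensor $\varrho\in V^*\otimes V^*$, and $\gr(G)$ is a quotient of the algebra $A$ generated by $V^*$ with the single relation $\varrho$. Call $(\chi_1,\ldots,\chi_m)\in V^m$ a {\it chain} if $\chi_i\cup\chi_{i+1}=0$ for all $i$. A chain defines a linear form on $A_m$. By \cite[Theorem 3.5]{PS}, every chain of a Demushkin group is the superdiagonal of a representation. By \eqref{eq:corner}, it remains to show that an element $a\in A_m$ which vanishes on all chains is zero.

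For a basis $x_1,\ldots,x_d$ of $V^*$, write $\varrho=\sum y_i\otimes x_i$. Then $y_i(\chi)=\chi\cup\psi_i$, where $(\psi_i)$ is the dual basis, and the $y_i$ form a basis. By the presentation of $A$, the equality $\sum a_ix_i=0$ holds exactly when $a_i=by_i$ for some $b\in A$ and all $i$. It follows by induction on the degree that
\begin{equation}
\label{eq:free}
a_1x_1+a_2x_2=0\ \Longrightarrow\ a_1=a_2=0\qquad\text{for independent }x_1,x_2\in V^*.
\end{equation}
Indeed, $by_3=0$, and so $b=0$ by the induction hypothesis.

We claim that if $0\neq y\in V^*$ and $a\in A_m$ vanishes on all chains with $y(\chi_m)=0$, then $a\in Ay$. This is clear for $m=1$. For $m>1$, take $x_d=y$ and write $a=\sum a_ix_i$. Consider chains ending in $\psi_i$ or in $\psi_i+\psi_j$, with $i\neq j$ less than $d$. By induction, $a_i=b_iy_i$ and $a_i+a_j\in A(y_i+y_j)$. By \eqref{eq:free}, the $b_i$ are all equal, say to $b$. Hence $a=(a_d-by_d)x_d$, as claimed. An element which vanishes on all chains therefore lies in $Ax_1\cap Ax_2$, which is zero by \eqref{eq:free}.

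Finally let $H,H'$ be separated. The space $\gr_m(H*H')$ is a direct sum indexed by the words of length $m$ in the letters $H,H'$. The summand of a word is the tensor product, over its maximal runs of equal letters, of $\gr_l(H)$ or $\gr_l(H')$, where $l$ is the length of the run. Fix a word. For a run in positions $j,\ldots,j+l-1$, let the corresponding group act on the coordinates $j,\ldots,j+l$ by any representation in $\U_{l+1}(\F_p)$. Runs of the same letter use disjoint coordinates, so this defines $H*H'\to\U_{m+1}(\F_p)$. By \eqref{eq:corner}, its corner entry vanishes on the other summands. On the chosen summand it is the tensor product of the corner entries of the runs, and these products span the dual space.
\end{proof}

\begin{lem}
\label{lem:failure}
Let $G=H*H'$ with $H'\neq1$. Assume that $H_{(e)}$ contains two elements whose classes $X,Y\in\gr_e(H)$ commute and are algebraically independent. Then $G$ does not have the kernel $(ek+3)$-unipotent property for any $k\geq p^4$.
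\end{lem}
\begin{proof}
Choose $0\neq Z\in\gr_1(H')$. Let $\xi,\eta,u,v,w$ each denote a pair of variables. Define linear maps $\mathcal D\colon\F_p[\xi,\eta]\to\gr(G)$ and $\iota\colon\F_p[u,v,w]\to\gr(G)$ by
\begin{align*}
\mathcal D\bigl(a(\xi)b(\eta)\bigr)&=\bigl[a(\ad X,\ad Y)Z,\ b(\ad X,\ad Y)Z\bigr],\\
\iota\bigl(a(u)b(v)c(w)\bigr)&=a(X,Y)\,Z\,b(X,Y)\,Z\,c(X,Y).
\end{align*}
Then $\mathcal D(f)=\iota\bigl(f(u-v,v-w)-f(v-w,u-v)\bigr)$. Let $\Pi(\xi,\eta)$ be the product of all $p^4-1$ non-zero linear forms over $\F_p$ in four variables. Take $f=\xi_1^j\Pi$ with $j=k-p^4+1$. Then $\mathcal D(f)=\iota(\Phi)$, where
\[
\Phi=\bigl((u_1-v_1)^j-(v_1-w_1)^j\bigr)\,\Pi(u-v,v-w).
\]
The polynomial $\Phi$ is non-zero and involves $v$. The monomials which involve $v$ have independent images under $\iota$ modulo the images of the other monomials, by the structure of a free product. So $\mathcal D(f)\neq0$. Being a Lie element, $\mathcal D(f)$ is the class of some $\sigma\in G_{(ek+2)}\setminus G_{(ek+3)}$.

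Let $\rho\colon G\to\U_{ek+3}(\F_p)$ be a representation. Its associated graded map sends $X,Y$ to commuting matrices supported on the $e$-th superdiagonal. Let $P_i\in\F_p^2$ be the pair of their $(i,i+e)$ entries. Commutation says that $P_i$ and $P_{i+e}$ are linearly dependent. So, on forms $a$ of degree $l$, the $(i,i+el)$ entry of $a(X,Y)$ is a multiple of evaluation at a point of $\F_p^2$. Hence the corner entry of $\rho(\sigma)$ is a linear combination of values of the trihomogeneous components of $\Phi$ at points $(P,P',P'')\in(\F_p^2)^3$.

For such a point, the vectors $(sP-s'P',\,s'P'-s''P'')$ depend linearly on three parameters. So they lie in a hyperplane defined over $\F_p$. Thus $\Phi(sP,s'P',s''P'')=0$ in $\F_p[s,s',s'']$, and every component of $\Phi$ vanishes at $(P,P',P'')$. Therefore $\rho(\sigma)=1$.
\end{proof}

\begin{thm}
\label{thm:classification}
Let $G$ be of elementary type. Then $G$ has the kernel $n$-unipotent property for all $n$ if and only if
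\[
G\simeq\Z_p^r\rtimes(H_1*\cdots*H_m),\qquad r,m\geq0,
\]
where the action is by a character and each $H_i$ is $\Z_p$, $\Z/2\Z$, or a Demushkin group of rank at least $3$.
\end{thm}
\begin{proof}
Such groups have the property by Lemmas~\ref{lem:extension} and~\ref{lem:separated}.

Conversely, assume that $G$ has the property for all $n$. By its construction, $G=\Z_p^r\rtimes H$, where either $H$ is basic, and we are done, or $H=H_1*\cdots*H_m$ with $m\geq2$. In the second case each $H_i$ is non-trivial, and is basic or of the form $\Z_p\rtimes M$ with $M$ of elementary type. If $M$ is finite, then $\Z_p\rtimes M$ is $\Z_p$ or $\Z_2\rtimes\Z/2\Z\simeq\Z/2\Z*\Z/2\Z$. So it suffices to exclude a factor $H_1=\langle\tau\rangle\rtimes M$ with $M$ infinite.

By induction on its construction, such an $M$ maps onto $\Z_p$ or onto $\Z/2\Z*\Z/2\Z$. So some $h\in M$ has a class in $\gr_1(M)$ which is not nilpotent: lift a generator in the first case, and the product of the two generators in the second. Let $X,Y\in\gr_p(H_1)$ be the classes of $\tau^p$ and $h^p$. They commute, because $[\tau^p,h^p]\in\langle\tau^{p^3}\rangle$ and $p^3>2p$.

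For all $i\geq0$ we have $X^{p^i}\neq0$, by the representations in the proof of Lemma~\ref{lem:extension}. In $\gr(M)$, the image of $X$ is zero and that of $Y^{p^i}$ is not. So $X^{p^i}$ and $Y^{p^i}$ are linearly independent. By the Poincar\'e--Birkhoff--Witt theorem for restricted Lie algebras, $X$ and $Y$ are algebraically independent. By Lemma~\ref{lem:failure}, the property fails for $H$ for some $n$. This contradicts Lemma~\ref{lem:extension}.
\end{proof}

\begin{ex}
The group $\Z_p^2*\Z_p$ is $G_F(p)$ for a field $F$ containing a primitive $p$-th root of unity; see for instance \cite[Theorem 1.2]{SZ}. By Lemma~\ref{lem:failure} with $e=1$, it does not have the kernel $n$-unipotent property for any $n\geq p^4+3$. So Theorem~\ref{thm:main} cannot be extended to all $n$.
\end{ex}

\end{document}
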